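\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\def\e{\varepsilon}
\def\al{\alpha}
\def\pd{\partial}
\def\re{\mathbb{R}}
\def\la{\lambda}
\def\La{\Lambda}
\def\mc{\mathcal}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title[A regularity criterion for Lagrangian equations]{A necessary and sufficient condition for regularity of Lagrangian mean curvature type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge3$, we find the necessary and sufficient condition on a smooth phase $\psi(x,u,Du)$ for all Lipschitz viscosity solutions of the Lagrangian mean curvature type equation to be smooth. Up to sign, the phase must be critical or supercritical, and $\tan(\psi-(n-1)\pi/2)$ must be convex in the gradient variable. The solutions are not assumed convex. Sufficiency allows Lipschitz dependence on $(x,u)$, and rests on a Jacobi inequality in which the phase acts as an additional eigenvalue. For every smooth phase violating the condition, we construct a $C^{1,1/3}$ singular solution. In particular, contrary to estimates in the literature, translating solitons of supercritical phase need not obey interior Hessian bounds. We also show that the Hessian of an entire Lagrangian mean curvature flow of supercritical phase can blow up in finite time.
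\end{abstract}

\maketitle

\section{Introduction}

In this paper, we determine which Lagrangian mean curvature type equations
\begin{equation}\label{slag}
\theta(D^2u):=\sum_{i=1}^n\arctan\la_i=\psi(x,u,Du)\in(-n\pi/2,n\pi/2)
\end{equation}
have an interior regularity theory. Here $\la_1\ge\dots\ge\la_n$ are the eigenvalues of $D^2u$. The graph $(x,Du(x))\subset\mathbb C^n$ is Lagrangian, with metric $g=I+(D^2u)^2$, and its mean curvature is $H=J\nabla_g\theta$ by Harvey-Lawson \cite{HL}. The phase is called subcritical, critical, or supercritical according as $|\theta|$ is less than, equal to, or greater than $(n-2)\pi/2$. Two families of equations motivate the problem.

\smallskip
\textbf{Prescribed phase.} For constant $\psi$, \eqref{slag} is the special Lagrangian equation, and the answer is known. Solutions are regular at critical and supercritical phases, by Warren-Yuan \cite{WaY} and Wang-Yuan \cite{WY14}. They can be singular at subcritical phases, by Nadirashvili-Vl\u{a}du\c{t} \cite{NV} and Wang-Yuan \cite{WY13}.

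\smallskip
\textbf{Solitons.} The gradient graphs of a solution of
\begin{equation}\label{flow}
u_t=\theta(D^2u)
\end{equation}
move by mean curvature. The singularity models of this flow have phases which depend on the gradient. For example, translators and self-similar solutions arise from
\begin{align}
\theta(D^2u)&=\theta_0+\ell\cdot Du,\label{tran}\\
\theta(D^2u)&=\theta_0+a(x\cdot Du-2u).\label{self}
\end{align}

Bhattacharya-Shankar \cite{BS} began the study of general phases. They proved that \emph{convex} viscosity solutions of \eqref{slag} are regular if $\psi(x,z,p)$ is $C^2$ and partially convex, meaning convex in $p$, and they gave singular solutions for some phases which are not partially convex. We remove the convexity of $u$ and decide the question for each individual phase. The right condition turns out to differ from partial convexity.

\medskip\noindent
\textbf{Notations.} Balls $B_r$ are centered at the origin. Viscosity solutions are continuous. When $\psi\ge(n-2)\pi/2$, we write
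\begin{equation}\label{f}
\gamma=\psi-\frac{(n-2)\pi}{2}\in[0,\pi),\qquad
f=\tan\Big(\psi-\frac{(n-1)\pi}{2}\Big)=-\cot\gamma\in[-\infty,\infty).
\end{equation}

\begin{definition}[Tan-convexity]
A continuous phase $\psi$ on $B_1\times\re\times\re^n$ is \emph{tan-convex} if $\psi\ge(n-2)\pi/2$ and, for each fixed $(x,z)$, the function $p\mapsto f(x,z,p)$ is either finite and convex, or identically $-\infty$.
\end{definition}

Our main result is the following classification.

\begin{theorem}\label{thm1}
Let $n\ge3$ and $\psi\in C^\infty(B_1\times\re\times\re^n)$. The following are equivalent.
\begin{enumerate}
\item One of $\psi$, $-\psi$ is tan-convex.
\item Every locally Lipschitz viscosity solution of \eqref{slag} on an open subset of $B_1$ is smooth.
\item For each ball $B\Subset B_1$, every family of smooth solutions of \eqref{slag} which is bounded in $C^1(B)$ has bounded Hessians at the center of $B$.
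\end{enumerate}
If they fail, then on some ball there is a viscosity solution which is $C^{1,1/3}$ and no better at the center, and smooth elsewhere. The same holds for $n=2$ if $\psi$ has no zeros.
\end{theorem}

The positive direction needs much less smoothness of the phase.

\begin{theorem}\label{thm2}
Let $n\ge2$, and let $\psi$ be tan-convex, with $\psi$ and $D_p\psi$ locally Lipschitz. If $n=2$, assume $\psi>0$. Let $u$ be a viscosity solution of \eqref{slag} on $B_1$, and assume one of the following:
\begin{enumerate}
\item[(a)] $u$ is locally Lipschitz;
\item[(b)] $\psi>(n-2)\pi/2$;
\item[(c)] $f\le C(1+|p|^2)$, locally uniformly in $(x,z)$.
\end{enumerate}
Then $u\in C^{2,\al}_{loc}(B_1)$ for every $\al<1$, and $|D^2u(0)|\le C(n,\psi,\|u\|_{C^{0,1}(B_{1/2})})$.
\end{theorem}

A nonconstant affine function of $p$ is tan-convex only in the range $\psi\ge(n-1)\pi/2$. So the threshold for mean curvature flow is $(n-1)\pi/2$, rather than the critical phase.

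\begin{theorem}\label{thm3}
Let $n\ge2$, $(n-2)\pi/2<\theta_0<(n-1)\pi/2$, and $\eta>0$.
\begin{enumerate}
\item For each $\ell\ne0$, the translator equation \eqref{tran} has smooth solutions $u_\e$ on a fixed ball $B_r$, bounded in $C^1$, with $|\theta(D^2u_\e)-\theta_0|<\eta$ and $|D^2u_\e(0)|\to\infty$. They converge to a singular viscosity solution.
\item There is a smooth solution of \eqref{flow} on $\re^n\times[0,T)$, $T<\infty$, which is initially quadratic outside a compact set, such that $|\theta(D^2u)-\theta_0|<\eta$ and $\sup|D^2u(\cdot,t)|\to\infty$ as $t\to T$. The submanifolds $(x,Du(x,t))$ continue to flow smoothly past time $T$.
\end{enumerate}
\end{theorem}

If $\theta\ge(n-1)\pi/2$, then $u$ is convex. In that range, translators are smooth by \cite{BS}, and entire flows remain smooth graphs for all time by Chau-Chen-Yuan \cite{CCY}.

\begin{remark}\label{rem:convex}
Tan-convexity has two interpretations. The set $\Gamma=\{M:\theta(M)>(n-2)\pi/2\}$ is convex by Yuan \cite{Y}, and
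\[
F(M):=\tan\big(\theta(M)-(n-1)\pi/2\big)
\]
is concave on $\Gamma$ by Takahashi \cite{T} and Chen \cite{Ch}. Hence for a tan-convex phase,
\begin{equation}\label{jets}
\{(p,M):\theta(M)\ge\psi(x,z,p)\}\quad\text{is convex for each }(x,z).
\end{equation}
Also, for $n=2$ and $\psi>0$, equation \eqref{slag} reads $\det(D^2u-fI)=1+f^2$. For this equation, tan-convexity is the weak form of the Ma-Trudinger-Wang condition \cite{MTW}, whose necessity in optimal transport is due to Loeper \cite{L}. In that dimension our singular solutions are of Heinz-Lewy type; see \cite{Sc}.
\end{remark}

\begin{remark}
Partial convexity is neither necessary nor sufficient. The phase $(n-1)\pi/2+\arctan p_1$ is tan-convex, but is strictly concave in $p_1$ for $p_1>0$. On the other hand, the phase in \eqref{tran} is affine.

In particular, Theorem \ref{thm3} contradicts the Hessian estimates stated for partially convex phases in \cite[Theorems 1.1 and 1.2]{BW25} and \cite[Theorem 1.1]{BSWY}, in the range $|\psi|<(n-1)\pi/2$. Both papers rely on \cite[Lemma 3.1]{BW25}. In Step 2.1 of its proof (arXiv version), the component $\sum_ih_{ii1}$ of the mean curvature is taken to be $g^{11}\pd_1\theta$, whereas it equals $\sqrt{g^{11}}\,\pd_1\theta$. The difference matters when $\la_n<0$ and $D_p\psi\neq0$. It does not affect the estimates for convex solutions in \cite{BW24}.
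\end{remark}

\begin{remark}
Every critical or supercritical phase $\psi(x,z)\ge0$ is tan-convex and satisfies (c). So for $n\ge3$, Theorem \ref{thm2} covers all viscosity solutions with Lipschitz phases of this form. Lipschitz cannot be weakened to H\"older, by the examples in \cite{B24}. We do not treat phases with zeros in dimension two.
\end{remark}

For $\psi=\psi(x)$, Hessian estimates were proved by Bhattacharya \cite{B21} for $C^{1,1}$ phases, by Zhou \cite{Z} for Lipschitz supercritical phases, and by Ding \cite{D} for Lipschitz phases reaching the critical value, using geometric measure theory. The corresponding gradient estimates are due to Bhattacharya-Mooney-Shankar \cite{BMS} for $C^2$ phases and to Chen-Zhou-Zhu \cite{CZZ} for Lipschitz phases. The case $\psi=\psi(x)$, $n\ge3$, of Theorem \ref{thm2} is obtained in \cite{CZZ} by combining their estimate with \cite{D}. Our proof does not use these estimates. Our gradient bound needs no derivatives of the phase, and no monotonicity in $u$; compare \cite[Theorem 1.2]{BSWY}.

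\medskip
The main step in Theorem \ref{thm2} is a Jacobi inequality for the logarithm of the Laplacian. Such inequalities go back to Qiu \cite{Q} in dimension three; see also \cite{Z}. When $\psi$ depends on $Du$ and $\la_n<0$, the third order terms contain a negative contribution of size $|\la_n||D_p\psi|^2\la_1^2$, which is too large to be treated as an error. Our observation is that, with $\la_0:=-f$, equation \eqref{slag} is the \emph{critical} special Lagrangian relation for the $n+1$ numbers $\la_0,\dots,\la_n$. Tan-convexity supplies exactly the quadratic term belonging to $\la_0$. The inequality is then proved by trading small angles among these numbers, with constants uniform down to the critical phase. The Hessian bound follows by the integral method of \cite{WaY,WY14}.

To reach viscosity solutions, we first treat smooth supercritical phases using the Lewy-Yuan rotation, in the form developed by Chen-Shankar-Yuan \cite{CSY} and used in \cite{BS}. Here the Jacobi inequality and the Hopf lemma replace the constant rank theorem. We then approximate a general phase by smooth supercritical ones, without losing tan-convexity. The singular solutions are smooth submanifolds which become vertical at one point, as in \cite{NV,WY13}; see also \cite{MoS}, and \cite{QT} for a related curvature equation. We show that the required fourth order jet exists whenever tan-convexity fails.

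\medskip
The paper is organized as follows. Section \ref{sec:jac} contains the Jacobi inequality. Sections \ref{sec:hess} and \ref{sec:grad} contain the Hessian and gradient estimates. Section \ref{sec:rot} treats smooth supercritical phases, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm2}. In Sections \ref{sec:sing} and \ref{sec:flow}, we construct the singular solutions and prove Theorems \ref{thm1} and \ref{thm3}.

\section{A Jacobi inequality for the Laplacian}\label{sec:jac}

We call $\arccot\la=\pi/2-\arctan\la\in(0,\pi)$ the \emph{angle} of $\la$. If $\gamma>0$ and $\la_0:=\cot\gamma$, then \eqref{slag} becomes
\begin{equation}\label{crit}
\sum_{i=0}^n\arccot\la_i=\pi .
\end{equation}
Only $\la_1\ge\dots\ge\la_n$ are ordered. Since $n\ge2$, \eqref{crit} gives $\la_i+\la_j>0$ for all $0\le i<j\le n$. In particular $\la_{n-1}\ge|\la_n|$. We also recall from \cite[Lemma 2.1]{WY14} that the elementary symmetric functions satisfy
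\begin{equation}\label{sigma}
\sigma_j(\la_1,\dots,\la_n)\ge0,\qquad 0\le j\le n-1.
\end{equation}
Throughout, $a_i=1+\la_i^2$.

\subsection{Trading angles}

The first lemma is the convexity of the critical level set \cite{Y}, in the form we need.

\begin{lemma}\label{lem:angle}
If $\sum_{i=0}^m\arccot\mu_i\le\pi$ and $\sum_{i=0}^ms_i=0$, then $\sum_{i=0}^m\mu_is_i^2\ge0$.
\end{lemma}

\begin{proof}
If $\mu,\nu$ have angles $\al,\beta$ with $\al+\beta<\pi$, then $\mu+\nu>0$ and
\[
\mu s^2+\nu t^2\ge\frac{\mu\nu}{\mu+\nu}(s+t)^2\ge\cot(\al+\beta)(s+t)^2.
\]
By induction, $\sum_{i\ge1}\mu_is_i^2\ge\cot\big(\sum_{i\ge1}\arccot\mu_i\big)s_0^2\ge-\mu_0s_0^2$.
\end{proof}

We will apply this after changing the $\la_i$ without increasing the total angle. The addition formula for the cotangent gives, for any $t>0$,
\begin{equation}\label{trade}
\arccot\Big(\la\pm\frac{1+\la^2}{t}\Big)=\arccot\la\mp\arccot(t\pm\la).
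\end{equation}
Thus raising $\la_i$ by $a_i/t$ frees the angle $\arccot(t+\la_i)$, and lowering $\la_i$ by $a_i/t$ costs the angle $\arccot(t-\la_i)$.

We consider two cases:
\begin{enumerate}
\item[(A)] $n\ge3$, and $S=1+\sum_{i=1}^n\la_i$;
\item[(B)] $n\ge2$, $|\la_0|\le K$, and $S=20n(1+K)+\sum_{i=1}^n\la_i$.
\end{enumerate}
In both cases $S\ge1+|\la_i|$ for $1\le i\le n$. Fix $k\in\{1,\dots,n\}$. For $s=(s_0,\dots,s_n)$, put
\begin{gather*}
E_k(s)=\sum_{i=0}^n\la_is_i^2+\sum_{\substack{1\le i\le n\\ i\ne k}}\frac{a_i(\la_i+\la_k)}{a_k}s_i^2,\\
W_k(s)=\frac1{\sqrt{a_k}}\sum_{i=1}^{n-1}(a_i-a_n)s_i,\qquad \Sigma(s)=\sum_{i=0}^ns_i .
\end{gather*}

\begin{lemma}\label{lem:alg}
Assume \eqref{crit}. The quadratic form $N_k^2:=E_k+12S\,\Sigma^2$ is nonnegative, and
\begin{align}
\sum_{i=1}^na_is_i^2&\le13S\,N_k^2,\label{coer}\\
|W_k|&\le\sqrt{\kappa S}\,N_k+C(S|\Sigma|+|s_0|).\label{alg}
\end{align}
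In case (A), $\kappa=\kappa(n)<2$ and $C=C(n)$. In case (B), $\kappa=11/10$ and $C=C(n,K)$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Proof of \eqref{coer}.} Given $1\le i\le n$ with $i\ne k$, choose a third index $j$ with $\la_j\le S$. We can take $j\ge1$ in case (A) and $j=0$ in case (B). The three angles sum to at most $\pi$, so
\[
\la_i\ge-\cot(\arccot\la_k+\arccot\la_j)=-\la_k+\frac{a_k}{\la_j+\la_k}\ge-\la_k+\frac{a_k}{2S}.
\]
Therefore
\[
E_k\ge\sum_{i=0}^n\la_is_i^2+\frac1{2S}\sum_{i\ge1,\,i\ne k}a_is_i^2.
\]
Raise one $\la_i$, with $i\ge1$ and $i\ne k$, by $a_i/(4S)$. This frees an angle of at least $\arccot(5S)\ge1/(6S)$. Then lower $\la_k$ by $a_k/(13S)$, and append a new number $12S$ with the variable $-\Sigma$. Each of these two operations costs at most $1/(12S)$. Lemma \ref{lem:angle} now gives \eqref{coer}.

\smallskip
\textbf{Step 2. Reduction of \eqref{alg}.} By Step 1, $N_k$ is a seminorm. The $k$-th coordinate vector satisfies $N_k(e_k)^2\le13S$ and $|W_k(e_k)|\le S$. Replacing $s$ by $s-\Sigma(s)e_k$ and using the triangle inequality, we may assume $\Sigma=0$, so that $N_k^2=E_k$.

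Put $d_i=a_i-a_n\in[0,a_i]$. By Cauchy-Schwarz, it suffices to find $w_1,\dots,w_{n-1}>0$ with
\begin{equation}\label{weights}
a_k\Big(E_k+\frac CS s_0^2\Big)\ge\sum_{i=1}^{n-1}w_is_i^2,\qquad\sum_{i=1}^{n-1}\frac{d_i^2}{w_i}\le\kappa S.
\end{equation}
Unless stated otherwise, we take $w_i=a_i(\la_i+\la_k)$ for $i\ne k$. Then
\begin{equation}\label{wi}
\frac{d_i^2}{w_i}=\frac{d_i}{a_i}\cdot\frac{\la_i^2-\la_n^2}{\la_i+\la_k}.
\end{equation}
If $k=n$, the first inequality in \eqref{weights} is immediate from Lemma \ref{lem:angle}.

\smallskip
\textbf{Step 3. Case (B).} Here $\la_n>-K$, so \eqref{wi} is at most $\la_i-\la_n\le\la_i+K$. If $k<n$, raise $\la_0$ by $a_0/(S/10-\la_0)\le C/S$, and lower $\la_k$ by $a_k/(S/10+\la_k)$. By \eqref{trade}, the total angle is unchanged. So we may take $w_k=a_k^2/(S/10+\la_k)$, which gives $d_k^2/w_k\le\la_k+S/10$. For every $k$, the sum in \eqref{weights} is at most $\sum_{i=1}^n\la_i+nK+S/10\le11S/10$.

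\smallskip
\textbf{Step 4. Case (A) with $k=n$.} If $\la_n\ge0$, then \eqref{wi} is at most $\la_i$, and the sum is at most $S$. Suppose $m:=-\la_n>0$, and put $x_i=m/\la_i$ for $1\le i<n$. The angles of $\la_1,\dots,\la_{n-1}$ sum to less than $\arccot m<\pi/2$. Superadditivity of the tangent gives $\sum x_i\le1$. By \eqref{wi},
\[
\frac{d_i^2}{w_i}\le m(1-x_i^2)\Big(\frac1{x_i}+1\Big)\le m\Big(\frac1{x_i}+1-x_i\Big)=\frac74\la_i-m\,h(x_i),
\]
where $h(x)=\frac3{4x}+x-1$. The function $h$ is convex on $(0,\infty)$ and decreasing on $(0,1/2]$. The mean of the $x_i$ is at most $1/2$, so $\sum h(x_i)\ge(n-1)h(1/2)\ge2$. Hence the sum in \eqref{weights} is at most $7S/4$.

\smallskip
\textbf{Step 5. Case (A) with $k<n$.} Since $\la_k\ge|\la_n|$, \eqref{wi} is at most $\la_i-|\la_n|$. The term $i=n$ in the second sum of $E_k$ is still unused. It raises $\la_n$, and frees the angle $\arccot\mu$, where
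\[
\mu=\la_n+\frac{a_k}{\la_k+\la_n}.
\]
We spend this angle to lower $\la_k$ by $a_k/(\mu+\la_k)$. So we may take $w_k=a_k^2/(\mu+\la_k)$, and
\[
\frac{d_k^2}{w_k}=\frac{d_k^2}{a_k^2}\Big(\la_k+\la_n+\frac{a_k}{\la_k+\la_n}\Big)\le(\la_k+\la_n)+(\la_k-\la_n)=2\la_k.
\]
As $n\ge3$, the sum in \eqref{weights} is at most $S+\la_k$. This proves \eqref{weights} with $\kappa=2-\e$ if $\la_k\le(1-\e)S$.

Suppose instead that $\la_k>(1-\e)S$. Then $S>1/\e$. Since $\sigma_2\ge0$, we have $\sum_{i\ge1}\la_i^2\le S^2$, so $|\la_i|\le\sqrt{2\e}\,S$ for $i\ge1$, $i\ne k$. For small $\e$ this forces $k=1$. Let $o(1)$ denote quantities tending to zero with $\e$, at a rate depending only on $n$. The angle freed by $\la_n$ is $(1+o(1))/S$. We now also halve $w_2$, and use the other half of that term to raise $\la_2$. This frees the additional angle
\[
\arccot\Big(\la_2+\frac{2a_1}{\la_1+\la_2}\Big)=\frac{1+o(1)}{2S}.
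\]
The total freed angle is $\arccot\mu'$ with $\mu'=(2/3+o(1))S$. Taking $w_1=a_1^2/(\mu'+\la_1)$, we get $d_1^2/w_1\le(5/3+o(1))S$. For $1<i<n$, we have $d_i^2/w_i\le2\la_i=o(1)S$. So \eqref{weights} holds with $\kappa=2-\e$ in all cases, once $\e=\e(n)<1/4$ is small.
\end{proof}

\subsection{The differential inequality}

In the rest of this section and in the next, $\psi=\psi(x,p)$ is smooth and $u$ is a smooth solution of \eqref{slag}. We assume that at the points $(x,Du(x))$,
\begin{equation}\label{struct}
0<\gamma\le\pi-\delta,\qquad D_p^2f\ge0,\qquad|D_x\psi|+|D_xD_p\psi|\le\La,\qquad|D_p\psi|\le\La\gamma,
\end{equation}
where $0<\delta<\pi/2$. We work either in case (A), or under the additional assumption $\gamma\ge\delta$ in case (B), with $K=\cot\delta$. So $S$ is $\Delta u$ plus a constant.

\begin{proposition}\label{prop:jac}
Let $b=\ln S$, $\xi(x)=(D_x\psi)(x,Du(x))$, and $Y=\xi/S$. Then $|Y|_g\le\La$, and for $0<c<2/\kappa-1$,
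\begin{align}
\Delta_gb&\ge c|\nabla_gb|^2+S^{-1}\dv\xi-C,\label{jac1}\\
\Delta_gb&\ge c|\nabla_gb|^2+\dv_gY-C,\label{jac2}
\end{align}
where $C=C(n,\La,\delta,c)$. In case (B), we may take $c=3/4$.
\end{proposition}

\begin{proof}
We compute at a point where $D^2u$ is diagonal. The bound on $Y$ follows from $a_i\le S^2$. Let $\Theta(x)=\psi(x,Du(x))$ and $\mc L=g^{ij}\pd_{ij}-\psi_{p_j}\pd_j$. Differentiating the equation once and twice gives
\begin{gather*}
\sum_i\frac{u_{iik}}{a_i}=\Theta_k=\xi_k+\psi_{p_k}\la_k,\\
\mc LS=\sum_{i,j,k}\frac{\la_i+\la_j}{a_ia_j}u_{ijk}^2+\sum_k\big(\psi_{p_kp_k}\la_k^2+\psi_{x_kp_k}\la_k\big)+\dv\xi .
\end{gather*}
For each $k$, define $s^k\in\re^{n+1}$ by
\[
s_0^k=-\psi_{p_k}\la_k,\qquad s_i^k=u_{iik}/a_i\quad(1\le i\le n).
\]
Then $\Sigma(s^k)=\xi_k$ is bounded, and $|s_0^k|\le CS$. The condition $f_{p_kp_k}\ge0$ says that $\psi_{p_kp_k}\ge2\la_0\psi_{p_k}^2$, so
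\[
\psi_{p_kp_k}\la_k^2\ge2\la_0(s_0^k)^2.
\]
We discard the nonnegative terms in which $i,j,k$ are distinct. The remaining third order terms, together with these lower bounds, add up to $2\sum_kE_k(s^k)$. With $Z^2=S^{-1}\sum_kN_k(s^k)^2$, we obtain
\begin{equation}\label{Lb}
\mc Lb\ge2Z^2-|\nabla_gb|^2+S^{-1}\dv\xi-C.
\end{equation}

Next we bound the gradient of $b$. If $\la_n<0$, then $|\la_n|<\cot\gamma\le1/\gamma$. If $\la_n\ge0$, then $\la_n\le\cot(\delta/n)$. In both cases $\gamma\sqrt{a_n}\le C$. Since $a_n\le a_k$, \eqref{struct} gives $\sqrt{a_n}\,|\Theta_k|\le C\sqrt{a_k}$. Hence
\[
\frac{\pd_kS}{\sqrt{a_k}}=W_k(s^k)+\frac{a_n\Theta_k}{\sqrt{a_k}}=W_k(s^k)+O(S),
\]
and \eqref{alg} yields
\begin{equation}\label{gradb}
|\nabla_gb|\le\sqrt\kappa\,Z+C.
\end{equation}

It remains to change the operator and the divergence. From $H=J\nabla_g\Theta$ we have $\Delta_gx_j=-\la_j\Theta_j/a_j$. Therefore
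\[
|(\Delta_g-\mc L)b|=\Big|\sum_j\frac{\psi_{p_j}-\la_j\xi_j}{a_j}\,b_j\Big|\le C|\nabla_gb|\le C(1+Z).
\]
Let $V=\sqrt{\det g}$. Then $\pd_k\ln V=\sum_{i\ge1}\la_is_i^k$, so $|D\ln V|\le CSZ$ by \eqref{coer}. Thus
\[
|\dv_gY-S^{-1}\dv\xi|=|S^{-1}\xi\cdot D\ln V-Y\cdot Db|\le C(1+Z).
\]
Since $(1+c)\kappa<2$, both errors are absorbed in \eqref{Lb} using \eqref{gradb}. Finally, $2/\kappa-1=9/11>3/4$ in case (B).
\end{proof}

\section{The Hessian estimate}\label{sec:hess}

\begin{proposition}\label{prop:hess}
In the setting of Proposition \ref{prop:jac}, suppose $u$ is defined on $B_r$ and $|Du|\le R$. Then $|D^2u(0)|\le C(n,r,R,\La,\delta)$.
\end{proposition}

\begin{proof}
Write $dv=Vdx$. Below, $w\ge0$ is smooth and $\zeta\ge0$ is a cutoff function in $B_r$.

\smallskip
\textbf{Step 1. A Poincar\'e inequality.} The Newton tensor $T_{j-1}=\pd\sigma_j/\pd M$ of a Hessian is divergence free, so $j\sigma_j=\dv(T_{j-1}Du)$. Its $i$-th eigenvalue does not involve $\la_i$, and is bounded by $CV/\sqrt{a_i}$. Hence $|T_{j-1}Dw|\le CV|\nabla_gw|$. For compactly supported $w$, this gives
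\[
\Big|\int w\sigma_j\,dx\Big|\le C\int|\nabla_gw|\,dv,\qquad 0\le j\le n,
\]
where for $j=0$ we use $n=\dv x$. Now $\sum_j\mathrm i^j\sigma_j=\det(I+\mathrm iD^2u)=Ve^{\mathrm i\Theta}$. So $V\sin(\gamma+\delta/2)$ is a linear combination of the $\sigma_j$ with constant coefficients, and it is at least $V\sin(\delta/2)$. We conclude that
\begin{equation}\label{poin}
\int w\,dv\le C\int|\nabla_gw|\,dv\qquad\text{for compactly supported }w\ge0.
\end{equation}

\smallskip
\textbf{Step 2. Localization.} Differentiate $\det(I+\mathrm i(D^2u+tI))$ at $t=0$ and take absolute values. By \eqref{sigma}, this gives $V\sum_i a_i^{-1}\le C\sum_{j<n}\sigma_j$. Applying \eqref{poin} to $\zeta^2w$ and using Young's inequality, we get
\[
\int\zeta^2w\,dv\le C\int\zeta^2|\nabla_gw|\,dv+C\sum_{j<n}\int|D\zeta|^2w\sigma_j\,dx .
\]
For $1\le j<n$, \eqref{sigma} implies $T_{j-1}\ge0$, and its trace is $(n-j+1)\sigma_{j-1}$. Integration by parts gives
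\[
\int\zeta w\sigma_j\,dx\le C\int\zeta|\nabla_gw|\,dv+C\int|D\zeta|\,w\sigma_{j-1}\,dx .
\]
Iterating on nested balls, we find for $\rho<\rho'<r$,
\begin{equation}\label{loc}
\int_{B_\rho}w\,dv\le C_{\rho,\rho'}\Big(\int_{B_{\rho'}}|\nabla_gw|\,dv+\int_{B_{\rho'}}w\,dx\Big).
\end{equation}

Taking $w=1$ bounds the volume of the graph over each smaller ball. Fix $c$ in \eqref{jac2}. Testing with $\zeta^2$ then bounds $\int|\nabla_gb|^2dv$ on each smaller ball. Also $0\le b\le S$, and $\int_{B_{\rho'}}S\,dx\le C$ by the divergence theorem. So \eqref{loc} with $w=b$ gives
\begin{equation}\label{L1}
\int_{B_{r/2}}(1+b)\,dv\le C.
\end{equation}

\smallskip
\textbf{Step 3. Moser iteration.} Let $w=1+b$ and $q\ge2$. Testing \eqref{jac2} with $\zeta^2w^{q-1}$ gives
\[
\int|\nabla_g(\zeta w^{q/2})|^2dv\le Cq^2\int(\zeta^2+|D\zeta|^2)w^q\,dv .
\]
The mean curvature satisfies $|H|^2=\sum_k\Theta_k^2/a_k\le C$. We apply the Michael-Simon inequality \cite{MS}, $\|h\|_{L^{n/(n-1)}(dv)}\le C(n)\int(|\nabla_gh|+|H||h|)\,dv$, to $h=\zeta^2w^q$, and obtain
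\[
\|\zeta^2w^q\|_{L^{n/(n-1)}(dv)}\le Cq^2\int(\zeta^2+|D\zeta|^2)w^q\,dv .
\]
Moser's iteration, followed by the usual interpolation from $L^2$ to $L^1$, bounds $w(0)$ by a multiple of \eqref{L1}. Since $|\la_i|\le S=e^b$, the proof is complete.
\end{proof}

\section{Gradient bounds without derivatives of the phase}\label{sec:grad}

We use the method of Ishii-Lions \cite{IL}. See Li-Wei \cite{LW} for a two-point argument at constant subcritical phase in dimension three.

\begin{lemma}\label{lem:two}
Let $u$ be a viscosity solution of \eqref{slag}, with $\psi\ge(n-2)\pi/2$ continuous. Let $\omega\in C^2$ and $N\ge0$. Suppose
\[
u(x)-u(y)-\omega(|x-y|)-N|x-x_0|^2
\]
has an interior local maximum at $(x,y)$, with $x\ne y$. Put $e=(x-y)/|x-y|$ and $p=\omega'(|x-y|)e$. Then
\begin{equation}\label{two}
-\omega''(|x-y|)\le8N+C_n\big(1+f^+(y,u(y),p)\big).
\end{equation}
\end{lemma}

\begin{proof}
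We may assume $W:=-\omega''(|x-y|)>0$. The theorem on sums \cite[Theorem 3.2]{CIL} gives matrices $X,X'$ such that $\theta(X+2NI)\ge(n-2)\pi/2$, $\theta(X')\le\psi(y,u(y),p)$, and
\[
X(\eta+te)\cdot(\eta+te)\le X'\eta\cdot\eta-\tfrac12Wt^2\qquad\text{for all }\eta\in\re^n,\ t\in\re .
\]
The smallest eigenvalue of $X'$ is at most $\tan(\psi/n)\le K:=C(n)(1+f^+)$, with $\psi,f$ evaluated at $(y,u(y),p)$. Let $\nu$ be a corresponding unit eigenvector. For $\xi=s\nu+te$, we have $s^2\le2|\xi|^2+2t^2$, so
\[
X\xi\cdot\xi\le Ks^2-\tfrac12Wt^2\le2K|\xi|^2-(\tfrac12W-2K)t^2 .
\]
If $W\le4K$, we are done. Otherwise $\nu$ and $e$ are independent, since $\xi=0$ forces $t=0$. On their span, $X\le2KI$ and $Xe\cdot e\le-W/2$. Any two eigenvalues of $X+2NI$ have nonnegative sum, so its trace on this plane is nonnegative. Thus $0\le-W/2+2K+4N$.
\end{proof}

\begin{proposition}\label{prop:lip}
Under (b) or (c) of Theorem \ref{thm2}, $u$ is locally Lipschitz.
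\end{proposition}

\begin{proof}
Fix a point $x_*$, let $r$ be small, and put $m=\osc_{B_{2r}(x_*)}u$. Let $x_0\in B_{r/2}(x_*)$ and $\omega(t)=\eta(2t/r-t^2/r^2)$ on $[0,r]$. We choose $\eta>0$ first and $r$ second, so we may assume $m\le\eta$.

Assume (c). Consider the function in Lemma \ref{lem:two}, with $N=4m/r^2$, on the set $|x-x_0|\le r/2$, $|x-y|\le r$. A positive maximum would be interior, with $x\ne y$. Then \eqref{two} would give $2\eta\le32m+C(r^2+\eta^2)$. This is false if $\eta$ and then $r$ are small. Taking $x=x_0$, we get $u(x_0)-u(y)\le2\eta|x_0-y|/r$ for $|y-x_0|\le r$.

Assume (b). Then $f$ is finite, continuous, and convex in $p$, so locally $f\ge-C(1+|p|)$. A matrix $M$ with $\theta(M)\ge\psi$ satisfies $M\ge fI$. Take $\eta=1$. A positive maximum of $u(x)-u(x_0)-\omega(|x-x_0|)$ on $|x-x_0|\le r$ would give $2/r^2\le C(1+2/r)$, which is false for small $r$. So $u(x)-u(x_0)\le2|x-x_0|/r$.
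\end{proof}

\section{Regularity for smooth supercritical phases}\label{sec:rot}

The rotation $\bar x+\mathrm i\bar y=e^{-\mathrm i\beta}(x+\mathrm iy)$ takes the gradient graph of $v$ to the gradient graph of a new potential $\bar v$, provided $U=\sin\beta\,v+\cos\beta\,|x|^2/2$ is uniformly convex. It decreases each $\arctan\la_i$ by $\beta$. We first record a known consequence of the Evans-Krylov theorem; see the discussion in \cite{BSWY}.

\begin{lemma}\label{lem:EK}
If $v\in C^{1,1}$ and $\theta(D^2v)=\Theta(x)$ almost everywhere, with $\Theta\ge(n-2)\pi/2$ Lipschitz, then $v\in C^{2,\al}_{loc}$ for every $\al<1$.
\end{lemma}

\begin{proof}
Rotate on a ball by a small angle $\beta<0$. The map $x\mapsto\bar x$ is bi-Lipschitz, so the new phase is Lipschitz, and $D^2\bar v$ lies almost everywhere in a compact subset of $\Gamma$. The infimum of the tangent planes of $F$ at the points of this set is a concave, uniformly elliptic operator which agrees with $F$ there. By \cite[Theorems 6.6 and 8.1]{CC}, $\bar v\in C^{2,\al_0}_{loc}$ for some $\al_0>0$. Rotating back, the same holds for $v$. Linear $W^{2,q}$ estimates for difference quotients then give $v\in W^{3,q}_{loc}$ for all $q<\infty$.
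\end{proof}

\begin{proposition}\label{prop:super}
Let $\psi=\psi(x,p)$, and suppose $f$ is finite, smooth, and convex in $p$ on $\Omega\times B_{2R}$. If $v$ is a viscosity solution of \eqref{slag} on $\Omega$ with Lipschitz constant at most $R$, then $v$ is smooth.
\end{proposition}

\begin{proof}
Fix a ball $B\Subset\Omega$, and $\delta\in(0,\pi/2)$ such that $\delta\le\gamma\le\pi-\delta$ near $\overline B\times\overline B_R$. Then $D^2v\ge-\cot\delta\,I$ near $\overline B$. With $\beta=\delta/(2n)$, the function $U$ is uniformly convex. Following \cite{CSY}, let $U^*$ be its Legendre transform over $\overline B$, and define $\bar v$ by
\[
\sin\beta\,\bar v(\bar x)=\cos\beta\,|\bar x|^2/2-U^*(\bar x).
\]
Then $\bar v\in C^{1,1}$ on the open connected set $\Omega'=\pd U(B)$, where $\pd$ denotes the subdifferential. Its gradient graph is the rotation of $\mc M=\{(x,y):x\in B,\ y\in\pd v(x)\}$.

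\smallskip
\textbf{Step 1. $\mc M$ is smooth.} We claim that, in the viscosity sense,
\begin{equation}\label{rotated}
\theta(D^2\bar v)=\psi(x,y)-n\beta,\qquad x+\mathrm iy=e^{\mathrm i\beta}(\bar x+\mathrm iD\bar v).
\end{equation}
Since $v$ is semiconvex, $F(D^2v)=f(x,Dv)$ almost everywhere, and the singular part of $D^2v$ is nonnegative. Let $v_\e$ be the mollification of $v$. Jensen's inequality, for the increasing concave function $F$ and for the convex function $f(x,\cdot)$, gives
\[
F(D^2v_\e)\ge\big(f(\cdot,Dv)\big)_\e\ge f(x,Dv_\e)-C\e .
\]
So the rotations of $v_\e$ are smooth subsolutions of \eqref{rotated}, up to an error $O(\e)$. They converge to $\bar v$ locally uniformly in $\Omega'$. Hence $\bar v$ is a subsolution.

Now let a quadratic touch $\bar v$ from below at $\bar x_0$. It corresponds to a quadratic $P$ touching $U^*$ from above, and after an arbitrarily small perturbation, $D^2P>0$. Then $P^*$ touches $U$ from below at $DU^*(\bar x_0)$. Rotating the resulting supersolution inequality for $v$ gives the one for $\bar v$. This proves the claim.

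The right-hand side of \eqref{rotated} is supercritical and Lipschitz in $\bar x$. By Lemma \ref{lem:EK} and Schauder theory, $\bar v$ is smooth. So $g$ is a smooth metric on $\Omega'$.

\smallskip
\textbf{Step 2. $\mc M$ is nowhere vertical.} Let $\mu\ge0$ be the smallest eigenvalue of $D^2U^*$. By Sard's theorem $\mu\not\equiv0$, because $DU^*$ maps $\Omega'$ onto $B$. At points corresponding to $\{\mu>0\}$, $v$ is smooth and $1/\mu=\la_{\max}(D^2U)\le CS$, with $S$ as in case (B). Since $\psi$ is smooth, $|\dv\xi|\le CS$. So \eqref{jac1} with $c=3/4$ shows that $w=S^{-3/4}$ satisfies
\[
\Delta_gw\le Cw,\qquad0<w\le C\mu^{3/4}\qquad\text{in }\{\mu>0\}.
\]
Suppose $\mu$ has a zero. Then some ball in $\{\mu>0\}$, with closure in $\Omega'$, has a zero $\bar x_0$ on its boundary. For some unit vector $e$, the smooth nonnegative function $U^*_{ee}$ vanishes at $\bar x_0$. Hence $\mu\le U^*_{ee}\le C|\bar x-\bar x_0|^2$, and $w\le C|\bar x-\bar x_0|^{3/2}$. This contradicts the Hopf lemma. So $\mu>0$ in $\Omega'$, and $v$ is smooth in $B$.
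\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:proof}

By Proposition \ref{prop:lip}, $u$ is locally Lipschitz. The hypotheses are invariant under translation and quadratic rescaling, so it suffices to work near the origin. Let $L=1+\|u\|_{C^{0,1}(B_{1/2})}$ and $R=32L$. Constants $C$ will depend only on $n,\psi,L$. We replace $\psi$ by $\psi(x,u(x),p)$. The new phase does not depend on $z$ and is tan-convex. Both it and its $p$-gradient have Lipschitz constant at most $C$ on $B_{1/2}\times B_{4R}$.

Fix $C_0\ge1$ with $f\le C_0-1$ on this set. Let $q=A|x|^2/2$, with $A$ so large that $F((A-1)I)\ge C_0+1$. Fix $r<1/8$ so small that
\begin{equation}\label{r}
2Ar\le L,\qquad 8L/r>C_n(1+C_0),
\end{equation}
where $C_n$ is the constant in \eqref{two}. We will use the following observation twice. Suppose a phase is tan-convex with $f\le C_0$ for $|p|\le R$, and $w$ is a $C^2$ subsolution on a subset of $\overline B_{2r}$ with $|Dw|\le R$. Then
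\begin{equation}\label{strict}
(1-t)w+tq\quad\text{is a strict subsolution for }0<t<1.
\end{equation}
Indeed, both $(Dw,D^2w)$ and $(Dq,D^2q-I)$ belong to the convex set \eqref{jets}, restricted to $|p|\le R$.

\smallskip
\textbf{Step 1. Smooth subsolutions.} Put $\tau=1/(C_0-f)\in[0,1]$. Then $\gamma=G(\tau)$, where $G(t)=\arg(1-C_0t+\mathrm it)$ is smooth on $[0,2]$, with $G(0)=0$ and $G'>0$. So $\tau$ and $D_p\tau$ are Lipschitz. For each $x$, either $\tau(x,\cdot)\equiv0$, or $1/\tau(x,\cdot)$ is positive and concave on $B_{4R}$. In both cases,
\begin{equation}\label{harnack}
|D_p\tau|\le\tau/R\qquad\text{for }|p|\le3R.
\end{equation}
In particular, $\tau(x,p)$ is comparable to $m(x):=\tau(x,0)$ for $|p|\le3R$. For small $\e$, define
\[
\tau_\e(x,p)=\chi_\e(x)\tau(x,p),\qquad\chi_\e=(1-C_1\e/m)^+,
\]
with $\chi_\e=0$ where $m=0$. If $C_1$ is large, then on $B_{1/3}\times B_{3R}$,
\begin{equation}\label{below}
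\tau(x,p)-C\e\le\tau_\e(x,p)\le\tau(y,p)\qquad\text{whenever }|y-x|\le2\e.
\end{equation}
Since $|D\chi_\e|\le C/m$, \eqref{harnack} also gives, almost everywhere and uniformly in $\e$,
\begin{equation}\label{taue}
|D_x\tau_\e|+|D_xD_p\tau_\e|\le C,\qquad|D_p\tau_\e|\le C\tau_\e .
\end{equation}

The phase $\psi'_\e=(n-2)\pi/2+G(\tau_\e)$ is tan-convex on $B_{1/3}\times B_{3R}$, because $\chi_\e$ does not depend on $p$. For fixed $x\in B_{1/3}$, the set
\[
\mc K_x=\{(p,M):|p|\le L,\ \theta(M)\ge\psi'_\e(x,p)\}
\]
is therefore closed and convex. It is also stable under adding nonnegative matrices to $M$. By \eqref{below}, it contains the jet of every test function touching $u$ from above in $B_{2\e}(x)$. Sup-convolutions of $u$ with small parameter are semiconvex, and have jets in $\mc K_x$ almost everywhere in $B_{\e}(x)$. So their mollifications at scale $\e$ have jets in $\mc K_x$ at $x$. Letting the parameter tend to zero, we see that the mollification $u_\e$ of $u$ is a classical subsolution for the phase $\psi'_\e$. By \eqref{strict},
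\[
\underline u_\e=(1-\e)u_\e+\e q
\]
is a smooth strict subsolution on $\overline B_{2r}$. Moreover, $|D\underline u_\e|\le L$ and $\underline u_\e\to u$ uniformly.

\smallskip
\textbf{Step 2. Smooth supercritical phases.} Let $0<\eta<\e$ and $h=1/(\tau_\e+\eta)$. This function is concave in $p$, since $t\mapsto t/(1+\eta t)$ is concave and increasing. By \eqref{taue},
\[
|D_xh|+|D_xD_ph|\le Ch^2,\qquad|D_ph|\le Ch .
\]
Let $\tilde h$ be a mollification of $h$ in $(x,p)$. It is concave in $p$. Since $h\ge1/2$ is uniformly continuous, $\tilde h$ satisfies the same inequalities with $2C$ if the mollification scale is small enough. On $B_{1/4}\times\overline B_{2R}$, put
\[
f_\e=C_0-\tilde h,\qquad\psi_\e=(n-1)\pi/2+\arctan f_\e=(n-2)\pi/2+G(1/\tilde h).
\]
These phases are smooth and satisfy \eqref{struct}, with $\La$ and $\delta$ independent of $\e$. We choose $\eta$, and then the mollification scale, so small that $|\psi_\e-\psi'_\e|\le\e$ and $\underline u_\e$ is still a subsolution for $\psi_\e$ on $\overline B_{2r}$. Then $\psi_\e\to\psi$ uniformly. If $n=2$, it follows that $\psi_\e$ has a uniform positive lower bound, so case (B) applies. If $n\ge3$, we use case (A).

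Extend $f_\e(x,\cdot)$ to $\re^n$ as the supremum of its tangent planes at the points of $\overline B_{2R}$. The extension is convex in $p$, and $|f_\e(x,p)-f_\e(y,p)|\le C_\e|x-y|(1+|p|)$.

\smallskip
\textbf{Step 3. A Dirichlet problem.} The equation $\theta(D^2v)=\psi_\e(x,Dv)$ has a comparison principle on open subsets of $B_{2r}$. Indeed, if $w$ is a viscosity subsolution, then $w_t=(1-t)w+tq$ satisfies $F(D^2w_t)\ge f_\e(x,Dw_t)+t$ in the viscosity sense. If comparison failed, doubling variables as in \cite[Section 3]{CIL} would give, for a fixed small $t$, matrices $X\le X'$ in $\Gamma$ with
\[
f_\e(x,p)+t\le F(X)\le F(X')\le f_\e(y,p)
\]
and $|x-y|(1+|p|)\to0$. This is impossible.

We choose the domain so that both barriers are explicit. Let
\[
P(x)=u(0)+\frac{4L}r(r^2-|x|^2),\qquad \Omega_\e=\{x\in B_{2r}:\underline u_\e<P\}.
\]
For small $\e$ we have $B_{r/2}\subset \Omega_\e\Subset B_{2r}$. The concave function $P$ is a supersolution, and $P=\underline u_\e$ on $\pd \Omega_\e$. Perron's method \cite[Theorem 4.1]{CIL} gives a viscosity solution $v_\e\in C(\overline{\Omega_\e})$ with $\underline u_\e\le v_\e\le P$.

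Let $\omega(t)=R(t-t^2/(8r))$ on $[0,4r]$. Then $\omega(t)\ge16Lt$, $0\le\omega'\le R$, and $-\omega''=8L/r$. Both barriers are $16L$-Lipschitz on $B_{2r}$. Hence $v_\e(x)-v_\e(y)\le\omega(|x-y|)$ if $x$ or $y$ lies on $\pd \Omega_\e$. Lemma \ref{lem:two} with $N=0$, together with \eqref{r}, excludes a positive interior maximum of the difference. So $v_\e$ is $R$-Lipschitz. By Proposition \ref{prop:super}, it is smooth.

\smallskip
\textbf{Step 4. The limit.} Let $\Omega=\{x\in B_{2r}:u<P\}$. Each compact subset of $\Omega$ lies in $\Omega_\e$ for small $\e$. Proposition \ref{prop:hess} bounds $D^2v_\e$ locally uniformly in $\Omega$, and gives $|D^2v_\e|\le C$ on $B_{r/4}$. A subsequence converges to a solution $v\in C^{1,1}_{loc}(\Omega)$ of $\theta(D^2v)=\psi(x,Dv)$. By Lemma \ref{lem:EK}, $v\in C^{2,\al}_{loc}(\Omega)$ for every $\al<1$.

We have $u\le v\le P$, so $v$ extends continuously with $v=u$ on $\pd \Omega$. By \eqref{strict} and the supersolution property of $u$, the function $(1-t)v+tq-u$ has no interior maximum. Letting $t\to0$ gives $v\le u$. Thus $u=v$ in $\Omega$, which proves both the regularity and the estimate. \qed

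\section{Singular solutions and proof of Theorem \ref{thm1}}\label{sec:sing}

We use the partial Legendre transform. Let $v(y)$, $y=(y_1,y')$, be smooth with $v_{11}<0$. The formulas
\begin{equation}\label{leg}
x=(-v_1,y'),\qquad u(x)=v-y_1v_1,\qquad Du(x)=(y_1,D'v)
\end{equation}
define a smooth function $u$. Its gradient graph is obtained from that of $v$ by multiplying the first complex coordinate by $\mathrm i$. We have
\begin{equation}\label{legangle}
u_{11}=-1/v_{11},\qquad\theta(D^2u)=\theta(D^2v)+\pi/2 .
\end{equation}
To check the second identity, note that $-v_{11}\det(I+\mathrm iD^2u)=\mathrm i\det(I+\mathrm iD^2v)$, so it holds modulo $2\pi$. It holds exactly for diagonal matrices, and the set of matrices with negative first entry is connected.

\begin{proposition}\label{prop:sing}
Let $n\ge2$, and let $\psi$ be smooth near $(x_0,z_0,p_0)$. Suppose there are real numbers $\la_j,s_j$, $2\le j\le n$, not necessarily ordered, such that at this point,
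\begin{equation}\label{bad}
\sum_{j=2}^n\arccot\la_j=\frac{n\pi}2-\psi,\qquad\sum_{j=2}^ns_j=\psi_{p_1},\qquad\psi_{p_1p_1}+2\sum_{j=2}^n\la_js_j^2<0 .
\end{equation}
Then for small $\e>0$, \eqref{slag} has smooth solutions $u_\e$ on a fixed ball around $x_0$, bounded in $C^{1,1/3}$, with
\[
u_\e(x_0)=z_0,\qquad Du_\e(x_0)=p_0,\qquad\pd_{11}u_\e(x_0)=1/\e .
\]
They converge to a viscosity solution which is smooth away from $x_0$, and is not $C^{1,\al}$ at $x_0$ for any $\al>1/3$.
\end{proposition}

\begin{proof}
After translating and subtracting an affine function, we may assume $(x_0,z_0,p_0)=0$. This does not change the $p$-derivatives of $\psi$. By \eqref{leg} and \eqref{legangle}, we want to solve
\[
\mc G[v]:=\theta(D^2v)+\pi/2-\psi\big((-v_1,y'),\,v-y_1v_1,\,(y_1,D'v)\big)=0 .
\]

\smallskip
\textbf{Step 1. The jet.} We construct quartic polynomials $P=P_\e$, depending smoothly on small $\e\ge0$, with $\mc G[P]=O(|y|^3)$. Subscripts on $P$ denote derivatives at the origin, and unspecified ones are zero. Let $\la_1=-\e$, and increase $\arctan\la_2$ by $\arctan\e$. With $D^2P(0)=\operatorname{diag}(\la_1,\dots,\la_n)$, we have $\mc G[P](0)=0$.

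The equation $\pd_k\mc G[P](0)=0$ prescribes $\sum_iP_{iik}/a_i$. For $k=1$, the prescribed value is $\psi_{p_1}+\e\psi_{x_1}$. We add $\e\psi_{x_1}$ to $s_2$, and take $P_{1jj}=a_js_j$ for $j\ge2$. For $k\ge2$, we solve for $P_{kkk}$. Note that $P_{11k}=0$ for every $k$.

The equation $\pd_{kl}\mc G[P](0)=0$ has the form $\sum_iP_{iikl}/a_i=R_{kl}$, where $R_{kl}$ is determined by the terms already chosen. When $\e=0$, the argument of $\psi$ along the $y_1$-axis is $(0,0,y_1e_1)+O(y_1^3)$. Therefore, at $\e=0$,
\[
R_{11}=\psi_{p_1p_1}+\sum_{i,j}\frac{\la_i+\la_j}{a_ia_j}P_{1ij}^2=\psi_{p_1p_1}+2\sum_{j\ge2}\la_js_j^2<0 .
\]
We take $P_{11ii}=-2c_\e$ for all $i$, where $2c_\e=-R_{11}/\sum_ia_i^{-1}$. For the remaining equations, with $k\le l$ and $l\ge2$, we solve for $P_{klll}$. Each of these unknowns appears in only one equation. We obtain
\[
\pd_{11}P_\e(y)=-\e-c_\e|y|^2,\qquad c_\e\to c_0>0 .
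\]

\smallskip
\textbf{Step 2. An exact solution.} Let $\mc X\subset C^{4,1/2}(\overline B_1)$ and $\mc Y\subset C^{2,1/2}(\overline B_1)$ be the subspaces of functions whose derivatives through order four and two, respectively, vanish at the origin. The operator $L_0=\sum_ia_i^{-1}\pd_{ii}:\mc X\to\mc Y$, with coefficients taken at $\e=0$, has a bounded right inverse. To see this, solve the Dirichlet problem and subtract the quartic Taylor polynomial of the solution, which $L_0$ annihilates.

For small $\rho$ and $0\le\e\le\rho$, define
\[
\mc N_\e(h)(y)=\rho^{-2}\,\mc G\big[P_\e+\rho^4h(\cdot/\rho)\big](\rho y).
\]
By Step 1, this maps the unit ball of $\mc X$ into $\mc Y$, and $\|\mc N_\e(0)\|=O(\rho)$. On that ball, $\|D\mc N_\e-L_0\|=O(\rho)$. The contraction mapping theorem gives zeros $h_\e=O(\rho)$ of $\mc N_\e$, depending continuously on $\e$. Fix $\rho$ small. The functions $v_\e=P_\e+\rho^4h_\e(\cdot/\rho)$ solve $\mc G=0$ in $B_\rho$, and are smooth by elliptic regularity. Since $|\pd_{11}(v_\e-P_\e)|\le C\rho|y|^2$,
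\begin{equation}\label{v11}
\e+c|y|^2\le-\pd_{11}v_\e\le\e+C|y|^2 .
\end{equation}

\smallskip
\textbf{Step 3. Transforming back.} Work on a fixed cube in $B_\rho$ centered at the origin. Integrating \eqref{v11} in $y_1$, and using that $\pd_1v_\e$ is Lipschitz in $y'$, we see that the map in \eqref{leg} satisfies $|x(y)-x(\tilde y)|\ge c|y-\tilde y|^3$, uniformly in $\e\ge0$. So its image contains a fixed ball around $0$, and its inverse is uniformly $C^{1/3}$.

For $\e>0$, \eqref{leg} gives smooth solutions $u_\e$ of \eqref{slag} on this ball, bounded in $C^{1,1/3}$, with $\pd_{11}u_\e(0)=1/\e$. They converge in $C^1$ to the transform $u_0$ of $v_0$, which is therefore a viscosity solution. By \eqref{v11}, $u_0$ is smooth away from the origin. On the $x_1$-axis, $|\pd_1u_0|=|y_1|$ is comparable to $|x_1|^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Replacing $u$ by $-u$ replaces $\psi$ by $-\psi(x,-z,-p)$. So Theorem \ref{thm2}, rescaling, and Schauder theory show that (1) implies (2) and (3). Suppose (1) fails. By Proposition \ref{prop:sing}, it suffices to verify \eqref{bad} at one point. Write $\phi=n\pi/2-\psi$.

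First suppose $\psi$ is subcritical at some point. Then $n\ge3$ and $\pi<\phi<(n-1)\pi$ there. We can split $\phi$ into $n-1$ angles in $(0,\pi)$, the first two of which sum to more than $\pi$. Their cotangents satisfy $\la_2+\la_3<0$. Take $s_2=\psi_{p_1}+t$, $s_3=-t$, and the other $s_j$ zero. Then \eqref{bad} holds for large $t$.

Otherwise $\psi$ has no zeros, and we may assume $\psi\ge(n-2)\pi/2$ everywhere. A convex function on a bounded interval cannot tend to $-\infty$ at an endpoint. So if $D_p^2f\ge0$ held wherever $f$ is finite, then $\psi$ would be tan-convex. Hence, after an orthogonal change of variables, there is a point where $\phi<\pi$ and $f_{p_1p_1}<0$, that is,
\begin{equation}\label{fail}
\psi_{p_1p_1}+2\cot\phi\;\psi_{p_1}^2<0 .
\end{equation}
Take $s_2=\psi_{p_1}$ and the other $s_j$ zero. Take $\la_3,\dots,\la_n$ large, and let the first equation in \eqref{bad} determine $\la_2$. Then $\la_2$ is as close to $\cot\phi$ as we like, and \eqref{bad} follows.
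\end{proof}

\section{Singular solutions to the translator equation \eqref{tran} and the flow \eqref{flow}}\label{sec:flow}

\begin{proof}[Proof of Theorem \ref{thm3}]
Here $\phi=n\pi/2-\theta_0\in(\pi/2,\pi)$, so $\cot\phi<0$.

For (1), take $e_1$ parallel to $\ell$. The phase $\theta_0+\ell\cdot p$ satisfies \eqref{fail} at the origin, so Proposition \ref{prop:sing} applies. By the uniform $C^{1,1/3}$ bound, the phases stay within $\eta$ of $\theta_0$ on a fixed smaller ball.

For (2), choose $\la_2,\dots,\la_n$ with $\sum_{j\ge2}\arccot\la_j=\phi$ and $\la_2<0$. Let $\zeta\in C_c^\infty(B_3)$ equal one on $B_2$. Let $\chi$ be smooth and convex, zero on $[0,1]$, and affine with positive slope on $[4,\infty)$. For large $A$, the function
\[
h(y)=\tfrac12\zeta(y)\,y_1y_2^2+A\chi(|y|^2)
\]
satisfies $h_{11}\ge0$ on $\re^n$. Consider
\[
v_t=\theta(D^2v)+\frac\pi2,\qquad v(y,0)=-\frac\e2y_1^2+\frac12\sum_{j\ge2}\la_jy_j^2+\mu h(y).
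\]
Fix $\mu>0$ so small that $|v_t-\theta_0|\le\eta/2$ at $t=0$, for all small $\e$. The derivatives of the initial data of each order at least two are bounded, uniformly in $\e$. By short time existence for uniformly parabolic equations, there is a smooth solution on a time interval $[0,T_0]$, with such bounds, where $T_0$ and the bounds are independent of $\e$. The maximum principle preserves $|v_t-\theta_0|\le\eta/2$.

At $t=0$ we have $v_{11}\le-\e$, with equality at the origin. Near the origin the initial data is cubic. Differentiating the equation twice in $y_1$ gives
\[
\pd_tv_{11}(0,0)=-\frac{2\la_2\mu^2}{(1+\la_2^2)^2}=:c>0 .
\]
So $v_{11}(0,t)\ge-\e+ct-Ct^2$, with $c$ and $C$ independent of $\e$. For small $\e>0$, there is therefore a first time $T\in(0,T_0)$ at which $\sup_yv_{11}=0$.

For $t<T$, \eqref{leg} defines an entire smooth function $u(\cdot,t)$, and $u_t=v_t$ at corresponding points. By \eqref{legangle}, $u$ solves \eqref{flow}, and $\sup u_{11}\to\infty$ as $t\to T$. The initial potential $u(\cdot,0)$ is quadratic outside a compact set, because $v(\cdot,0)$ is. Finally, the gradient graphs of $u$ are a fixed unitary image of those of $v$, which flow smoothly until time $T_0>T$.
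\end{proof}

The argument for (1) also applies to the self-similar equation \eqref{self} with $a\neq0$, at any $x_0\ne0$, since its phase is affine in $p$ with $D_p\psi=ax_0$. Thus shrinkers and expanders also have singular potentials, with phase near any given value between $(n-2)\pi/2$ and $(n-1)\pi/2$.

\end{document}
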